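# A sharp regularity threshold for the flow maps of periodic dispersive Burgers type equations, and global existence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The first part of this paper concerns the flow of $\partial_tu+u\partial_xu+|D|^{\alpha-1}\partial_xu=0$, $1<\alpha<2$, on periodic functions of mean zero. Said proved that it satisfies a Lipschitz estimate in $H^{s-(2-\alpha)}$ on bounded sets of $H^s$ when $s>\lceil\frac{\alpha}{\alpha-1}\rceil-\frac12$. We prove this estimate, together with local well-posedness, for $s>\frac34(2-\alpha)+\frac14(3-2\alpha)^+$. We also show that the statement fails below $\frac34(2-\alpha)$, so the threshold is sharp for $\alpha\ge\frac32$. In the second part we prove that smooth periodic solutions are global for every $\alpha>\frac32$. This is the periodic case of the global existence conjecture of Klein and Saut.

***Keywords***: flow map, dispersive Burgers equations, gauge transform, normal forms, bilinear estimates, global existence.

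## 1. Introduction

We study real valued solutions of
$$\partial_tu+u\partial_xu+|D|^{\alpha-1}\partial_xu=0\quad\text{on }\mathbb T=\mathbb R/2\pi\mathbb Z,\qquad 1<\alpha<2.\tag{1.1}$$
The mean is conserved, and $H^s_0$ denotes the real functions of $H^s(\mathbb T)$ with mean zero. The equation is quasi-linear, and Said measured how far its flow map is from being Lipschitz:

- for $s>\frac52$ it is not Lipschitz from bounded sets of $H^s$ to $C^0([0,T],H^\sigma)$ if $\sigma>s-(2-\alpha)$ [17];
- on $H^s_0$ with $s$ large, a loss of exactly $2-\alpha$ derivatives is enough [18].

Our aim is to find how much regularity the second statement needs.

This question is tied to the Cauchy theory. Well-posedness is classical for $s>\frac32$. The threshold was lowered on the line in [12, 14], and to $s>\frac52-\alpha$ on the torus by Jöckel [9]. The best results we know of are those of Molinet, Pilod and Vento [15]. On $\mathbb R$ and $\mathbb T$ they prove local well-posedness for
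$$s>\tfrac32-\tfrac{\alpha-1}{2-\alpha}\ \ (\alpha\le\tfrac43),\qquad s>\tfrac32(2-\alpha)\ \ (\tfrac43\le\alpha\le\tfrac53),\qquad s>\tfrac74-\tfrac34\alpha\ \ (\alpha\ge\tfrac53),\tag{1.2}$$
with differences of solutions estimated in negative Sobolev norms. For large times, Klein and Saut [10] conjectured from numerical evidence that solutions are global in the whole $L^2$ subcritical range $\alpha>\frac32$. This was proved for $\alpha>\frac{13}7$ on the line in [14], and for $\alpha>\frac53$ in [15], where the energy space is reached for $\alpha>\frac95$.

### 1.1. Flow map regularity on the torus

We first recall the result to be improved.

**Theorem 1.1** (Said [18]). *Let $\alpha\in]1,2[$ and $s>\lceil\frac\alpha{\alpha-1}\rceil-\frac12$. For data $u_0,v_0$ in a ball of $H^s_0$ and $T$ small enough,*
$$\sup_{0\le t\le T}\|(u-v)(t)\|_{H^{s-(2-\alpha)}}\le C\|u_0-v_0\|_{H^{s-(2-\alpha)}}.\tag{1.3}$$

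Let $\mathrm B_R$ be the open ball of radius $R$ in $H^s_0$, and put
$$s_\alpha=\tfrac34(2-\alpha)+\tfrac14(3-2\alpha)^+ .$$

**Theorem 1.2.** *Let $\alpha\in]1,2[$, $s>s_\alpha$ and $R>0$. There exist $T,C>0$, depending only on $\alpha,s,R$, with the following properties.*

- *Smooth data in $\mathrm B_R$ have smooth solutions on $[0,T]$. The flow map extends uniquely to a continuous map $\mathrm B_R\to C^0([0,T],H^s_0)$, whose values solve (1.1) in the sense of distributions.*
- *The estimate (1.3) holds for all $u_0,v_0\in\mathrm B_R$.*

**Theorem 1.3.** *Let $\alpha\in]1,2[$, $s<\frac34(2-\alpha)$ and $\sigma\ge-\frac12$. There are no $R,T,C>0$ such that all smooth data in $\mathrm B_R$ have smooth solutions on $[0,T]$ satisfying*
$$\sup_{0\le t\le T}\|(u-v)(t)\|_{H^\sigma}\le C\|u_0-v_0\|_{H^\sigma}.$$

We add some comments.

1. The choice $\sigma=s-(2-\alpha)$ is allowed in Theorem 1.3 down to the scaling index $s=\frac32-\alpha$. Thus $s_\alpha$ is the exact threshold for (1.3) when $\frac32\le\alpha<2$. As $\alpha\to2$ it tends to $0$, the index of Molinet's result for the Benjamin–Ono equation [13].
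2. The mean is removed by a Galilean transformation, so (1.1) is locally well-posed in $H^s(\mathbb T)$ for $s>s_\alpha$. This improves (1.2) for every $\alpha$. For the capillary model $\alpha=\frac32$, Theorem 1.1 requires $s>\frac52$, (1.2) requires $s>\frac34$, and $s_\alpha=\frac38$.
3. We do not settle the endpoint $s=s_\alpha$, nor the interval between $\frac34(2-\alpha)$ and $s_\alpha$ when $\alpha<\frac32$. Uniqueness is understood among limits of smooth solutions.

### 1.2. The global Cauchy problem

**Theorem 1.4.** *Let $\alpha\in]\frac32,2[$. Then (1.1) is globally well-posed in $H^s(\mathbb T)$ for all $s\ge1$, and smooth data have global smooth solutions. If $\alpha>\frac85$, it is globally well-posed for all $s\ge\frac{\alpha-1}2$, which includes the energy space.*

We make no claim on the line.

### 1.3. Strategy of the proof

For each dyadic frequency $N$, a finite sequence of normal forms reduces both (1.1) and its linearization to a linear equation with a low frequency transport term. For this equation we construct approximate solutions $e^{i(x\xi-t\xi|\xi|^{\alpha-1})+\Theta}$, where the gauge $\Theta$ is a polynomial of degree two in $u$. The quadratic part of the gauge lowers the order of the error from $2-\alpha$ to $3-2\alpha$.

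The gauge is rough in $(t,x)$. We therefore prove the $L^4$ and bilinear estimates from a Jacobian identity that involves only its first derivatives in these variables.

Several ideas come from earlier work.

- The gauge transform goes back to Tao [20]. It was combined with normal forms by Ifrim and Tataru [8], by Said [19] for the paralinearized version of (1.1), and by Ai and Liu [1]. The exponent $\frac34(2-\alpha)$ appears, for $\alpha\ge2$ on the line, in [1] and in Herr [7].
- Iterated normal forms are used in [2], and frequency dependent time intervals in [3, 11]. Our approximation by step functions comes from the theory of $U^p$ and $V^p$ spaces [6].
- The Jacobian identity is a variant of the bilinear virial and div-curl arguments of [16, 21].
- Theorem 1.3 uses modulated wave packets as in [4]. Theorem 1.4 uses modified energies in the spirit of [5, 15].

## 2. Study of the flow map

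### 2.1. Notation and key estimates

Put $a=\alpha-1$, $\omega(\xi)=\xi|\xi|^a$ and $L=i\omega(D)$. Divided differences are written $\omega[k,l]=\int_0^1\omega'(l+\tau(k-l))\,d\tau$. For dyadic $N\ge1$, $f_N=P_Nf$ is a smooth Littlewood–Paley piece with spectrum in $N/2\le|k|\le2N$. We write $L^pL^q=L^p_tL^q_x$. Functions on $[0,T]$, $T\le1$, are extended by zero to $[0,1]$.

From the classical theory we use that a smooth solution persists as long as its $H^2$ norm is bounded. It also depends differentiably on smooth data, and the differential solves
$$\partial_tw+Lw+\partial_x(uw)=0.\tag{2.1}$$

Given $s$ and $\nu\in]0,1[$, set
$$\kappa=\tfrac14(1-a+\nu),\qquad \gamma=1-a+2\kappa-2s.$$
We work in one of two cases.

- **(I)** $s>s_\alpha$, and $\nu>(1-2a)^+$ is so close to $(1-2a)^+$ that $\gamma<0$.
- **(II)** $a>\frac12$, $\nu=a$ and $s>\kappa=\frac14$.

In case (I), the inequalities $s>\frac{1-a}2+\kappa$ and $4\kappa\ge1-a$ give
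$$3s>2(1-a)+\kappa.\tag{2.2}$$
In both cases $\kappa<\frac12$ and
$$s>\kappa,\quad s+a>\tfrac12+\kappa,\quad 3s>1-a+\kappa,\quad\gamma<\min(\nu,2s),\quad 1-2a+(1+\kappa-3s)^+<\nu.\tag{2.3}$$
The letter $\delta$ denotes small positive exponents. The next three propositions are proved in Section 4.

**Proposition 2.1.** *There are norms $S_N$ for functions on $[0,1]\times\mathbb T$, monotone in $|f|$ and invariant under translations in $x$, such that*
$$\|f\|_{L^\infty L^2}\lesssim\|f\|_{S_N}\le\|f\|_{L^\infty L^2}+\|f\|_{L^2L^\infty},\qquad\|f\|_{S_N}\le\max(1,K/N)\|f\|_{S_K},\tag{2.4}$$
$$\|fg\|_{L^2L^2}\lesssim\min(N,K)^\kappa\|f\|_{S_N}\|g\|_{S_K}.\tag{2.5}$$
*If $\nu=a$, then also $\|f_N\|_{L^4L^\infty}\lesssim N^{1/4}\|f_N\|_{S_N}$.*

Define
$$\|F\|_{S_N^*}=\sup_{\|g\|_{S_N}\le1}\iint|Fg|,\qquad\|f\|_{S^\sigma}^2=\sum_NN^{2\sigma}\|f_N\|_{S_N}^2.$$
Let $u$ be a smooth solution of mean zero on $[0,T]$ with $\|u\|_{S^s}\le X$. Fix a small $c_0>0$. Let $\beta(k)$ be a smooth even cutoff at scale $c_0N$, equal to $1$ for $|k|\le c_0N$ and to $0$ for $|k|\ge2c_0N$. Put
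$$b=\beta(D)u,\qquad\mathcal L_N=\partial_t+L+b\partial_x+\tfrac12b_x .$$
The spatial part of $\mathcal L_N$ is skew-adjoint.

**Proposition 2.2.** *If $N\ge N_0(X)$ and $g$ is real and smooth on $[0,T]\times\mathbb T$, with spectrum in $N/4\le|k|\le4N$, then*
$$\|g\|_{S_N}\lesssim\|g\|_{L^\infty L^2}+N^{-\nu}\|\mathcal L_Ng\|_{S_N^*},$$
*with a constant independent of $X$.*

**Proposition 2.3.** *Let $f=u$ and $\sigma\ge s$. Alternatively, in case (I), let $f=w$ be a real smooth solution of (2.1) of mean zero, and let $\sigma=s-1+a$. If $c_0$ is small enough in terms of the exponents, there are real smooth $B_N,F_N$, with spectrum in $N/4\le|k|\le4N$, such that*
$$\mathcal L_N(f_N+B_N)=F_N .$$
*Put $\epsilon_N=N^\sigma(\|B_N\|_{S_N}+N^{-\nu'}\|F_N\|_{S_N^*})$, where $\nu'=0$ in case (I) and $\nu'=\nu$ in case (II). Then*
$$\epsilon_N\le C(X)N^{-\delta}\|u\|_{S^\sigma}\ \text{ if }f=u,\qquad\|(\epsilon_N)\|_{\ell^2}\le C(X)\|w\|_{S^{\sigma-\delta}}\ \text{ if }f=w.$$

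### 2.2. Proof of Theorem 1.2, the estimates on $H^s_0$

We are in case (I). The function $g=f_N+B_N$ satisfies
$$\|g\|_{L^\infty L^2}^2\le\|g(0)\|_{L^2}^2+2\|F_N\|_{S_N^*}\|g\|_{S_N}.$$
Proposition 2.2 then gives, with a constant independent of $X$,
$$N^\sigma\|f_N\|_{S_N}\lesssim N^\sigma\|f_N(0)\|_{L^2}+\epsilon_N\qquad(N\ge N_0(X)).\tag{2.6}$$
For $N\le N_1$ and $T\le1/N_1$ we use (2.4), Bernstein's inequality and the equation. Since $s+\sigma>0$, we get
$$\|f_N\|_{S_N}\lesssim\|f_N(0)\|_{L^2}+C(X,N_1)\,T\,\|f\|_{S^\sigma}.\tag{2.7}$$

*Bounds on the solution.* Take $f=u$, choose $N_1$ large and then $T$ small. We obtain
$$\|u\|_{S^\sigma}\le C_\sigma\|u_0\|_{H^\sigma}\quad\text{if }\|u\|_{S^s}\le X,\ T\le T(X,\sigma),\ \sigma\ge s,\tag{2.8}$$
where $C_\sigma\ge1$ does not depend on $X$.

To remove the assumption on $\|u\|_{S^s}$, let $Y(t)=\|\mathbf 1_{[0,t]}u\|_{S^s}$. On a compact interval where $u$ is smooth, (2.4) provides $h>0$ such that $\|\mathbf 1_{[t,t+h]}u\|_{S^s}\le C\|u(t)\|_{H^s}+1$ for all $t$. Hence
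$$Y(h)\le C'R+1,\qquad Y(t+h)\le C'Y(t)+1.$$
Take $X=C'C_sR+1$. By (2.8) and induction in steps of length $h$, we get $Y\le C_sR$ up to time $T(X,s)$. Now (2.8) with $\sigma=\max(s,2)$ shows that $u$ remains smooth up to a time depending only on $R$.

*Bounds on the linearized equation.* By (2.6) and (2.7),
$$\|w\|_{S^\sigma}\le C(X)\big(\|w(0)\|_{H^\sigma}+\|w\|_{S^{\sigma-\delta}}\big),$$
$$\|w\|_{S^{\sigma-\delta}}\lesssim\|w(0)\|_{H^\sigma}+\big(C(X,N_1)T+N_1^{-\delta}\big)\|w\|_{S^\sigma}.$$
Thus $\|w\|_{S^\sigma}\le C(R)\|w(0)\|_{H^\sigma}$ for $T\le T(R)$, with $\sigma=s-(2-\alpha)$. Integrating along the segment from $u_0$ to $v_0$ proves (1.3) for smooth data.

*Rough data.* Let smooth data converge in $\mathrm B_R$. By (1.3) the solutions converge in $C^0([0,T],H^{s-(2-\alpha)})$. By (2.6), for large $N$,
$$\|u_N\|_{L^\infty H^s}\lesssim\|P_Nu_0\|_{H^s}+C(R)N^{-\delta}.$$
The high frequency tails are therefore uniformly small, and the solutions converge in $C^0([0,T],H^s)$. This gives the continuous extension. Since $s>0$, both the equation and (1.3) pass to the limit. ∎

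### 2.3. Proof of Theorem 1.3, the lower bound on the threshold

We may assume $s\ge0$. Suppose that $R,T,C$ exist, and denote the flow by $\Phi_t$.

#### 2.3.1. The ansatz

Fix $0<\varepsilon<\frac{1-a}2$ with $s<\frac34(1-a)-\frac\varepsilon2$. For a large integer $N$, put
$$\eta=N^{-\frac{1-a}2},\quad M=\lfloor\eta^{-1}N^{-\varepsilon}\rfloor,\quad\mathcal N=\eta M^{-1/2},\quad V=\omega'(N),\quad Q(x)=\Big(\frac{\sin(Mx/2)}{M\sin(x/2)}\Big)^2.$$
Let $\zeta=\frac1\alpha-\frac1{2^\alpha-2}$. By convexity $2^\alpha<\alpha+2$ on $]1,2[$, so $\zeta\neq0$. For a fixed $\lambda>0$ define
$$A=\lambda\eta\,Q(x-Vt)\,e^{-i\zeta\lambda^2tQ(x-Vt)^2},\qquad A_2=\frac{-A^2}{2(2^a-1)N^a},\qquad A_3=\frac{-AA_2}{(3^a-1)N^a},$$
$$A_0=(V-|D|^a)^{-1}\Big(|A|^2-\frac1{2\pi}\int|A|^2\Big).$$
With $\vartheta=Nx-\omega(N)t$, let $U_\lambda$ be the function
$$A_0+2\operatorname{Re}\big(Ae^{i\vartheta}+A_2e^{2i\vartheta}+A_3e^{3i\vartheta}\big)$$
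minus its mean. This mean and its time derivative are $O(N^{-\infty})$.

#### 2.3.2. Main estimates

We let $N\to\infty$ with $\lambda$ fixed. We have $\|\partial_x^mA\|_{L^\infty}\lesssim M^m\eta$ and $\|\partial_x^mA\|_{L^2}\lesssim M^m\mathcal N$ for all $m$. Any $G$ with the latter bounds satisfies
$$\|Ge^{ij\vartheta}\|_{H^\sigma}=|jN|^\sigma\|G\|_{L^2}+o(N^\sigma\mathcal N)\qquad(j\ne0).$$
The Fourier coefficients of $Q^2$ are $O(1/M)$ and vanish for $|k|\ge2M$. Therefore
$$\|A_0-|A|^2/V\|_{L^\infty}\lesssim N^{-1}\big((M/N)^a+M^{-1}\big),\qquad\|A_0\|_{H^\sigma}\lesssim N^{-1}M^{\sigma-\frac12}\log M=o(N^\sigma\mathcal N).$$
These bounds hold for any index $\ge-\frac12$. In particular $\|U_\lambda\|_{L^\infty H^s}\lesssim N^s\mathcal N\to0$.

Write the residual $\mathcal R=\partial_tU_\lambda+LU_\lambda+\frac12\partial_xU_\lambda^2$ as $\sum_{|j|\le6}R_je^{ij\vartheta}+O(N^{-\infty})$. For $j\ne0$, expand $\omega$ at $jN$. The leading terms cancel because
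$$A_t+VA_x+iN\big(|A|^2A/V+A_2\bar A\big)=0,$$
$$(\omega(2N)-2\omega(N))A_2+NA^2=0,\qquad(\omega(3N)-3\omega(N))A_3+3NAA_2=0.$$
The remaining terms contain derivatives of the envelopes, or have degree at least four in $A$, or contain $A_0-|A|^2/V$. This gives
$$\|R_j\|_{L^2}\lesssim\big(M\eta+N^{-a}\eta+(M/N)^a+M^{-1}\big)\mathcal N=o(\mathcal N),$$
and each derivative costs a factor $M$. Since $|A|^2$ travels at speed $V$, we have $R_0=\partial_x(\frac12A_0^2+|A_2|^2+|A_3|^2)$. Its $H^\sigma$ norm is $O(N^{-1-a}M^{\sigma^+}\mathcal N)$. Altogether $\|\mathcal R\|_{L^\infty H^\sigma}=o(N^\sigma\mathcal N)$.

The assumed Lipschitz bound now justifies the approximation. The derivative of $\tau\mapsto\Phi_{T-\tau}(U_\lambda(\tau))$ is $d\Phi_{T-\tau}(U_\lambda(\tau))\mathcal R(\tau)$, and $U_\lambda(\tau)\in\mathrm B_R$. Hence
$$\|\Phi_T(U_\lambda(0))-U_\lambda(T)\|_{H^\sigma}\le CT\|\mathcal R\|_{L^\infty H^\sigma}=o(N^\sigma\mathcal N).$$

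Choose $\lambda'>\lambda$ with $|\zeta|T(\lambda'^2-\lambda^2)=\pi$. At time $T$, the phases of the two envelopes differ by an angle in $[\frac\pi2,\pi]$ wherever $Q^2\ge\frac12$. So, with $c_1,C_1$ independent of $\lambda$,
$$\|(U_\lambda-U_{\lambda'})(T)\|_{H^\sigma}\ge(c_1\lambda-o(1))N^\sigma\mathcal N,$$
$$\|(U_\lambda-U_{\lambda'})(0)\|_{H^\sigma}\le(C_1(\lambda'-\lambda)+o(1))N^\sigma\mathcal N.$$
It follows that $c_1\lambda\le CC_1(\lambda'-\lambda)$, which is false for large $\lambda$. ∎

## 3. Global existence for $\alpha>\frac32$

In this section $a>\frac12$, and $u$ is a smooth solution of mean zero.

### 3.1. A space-time bound from the energy

The quantities $\|u\|_{L^2}$ and $\int\frac12(|D|^{a/2}u)^2+\frac16u^3$ are conserved. We have $\|u\|_{L^3}^3\lesssim\|u\|_{H^{a/2}}^{1/a}\|u\|_{L^2}^{3-1/a}$ and $1/a<2$. Hence $\|u(t)\|_{H^{a/2}}\le R$ on the whole life span, with $R$ depending only on $\|u_0\|_{H^{a/2}}$.

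We use case (II) with $\frac14<s<\frac a2$. For $N\ge N_1(X)$, Propositions 2.2 and 2.3 give
$$N^s\|u_N\|_{S_N}\lesssim N^{s-a/2}R+C(X)N^{-\delta}\|u\|_{S^s}.$$
For $N\le N_1$ and $T\le1/N_1$, the same bound holds without the last term, by (2.4). Taking $N_1$ large gives $\|u\|_{S^s}\lesssim R$. The induction of Section 2.2 removes the assumption $\|u\|_{S^s}\le X$. Finally, the last assertion of Proposition 2.1 yields
$$\|u\|_{L^4(I;L^\infty)}\lesssim R\tag{3.1}$$
for every interval $I$ in the life span with $|I|\le T(R)$.

### 3.2. A modified energy

We use the notation of Appendix A, with all inputs equal to $u$. Put $k_{ij}=k_i+k_j$ and
$$e(k,l)=\frac{kl(k+l)}{\omega(k+l)-\omega(k)-\omega(l)},\qquad m_4=\sum_{1\le i<j\le4}k_{ij}\,e(k_i,k_j),$$
with $e=0$ when $k+l=0$. The identity $k_1^3+k_2^3+k_3^3=3k_1k_2k_3$, valid when $k_1+k_2+k_3=0$, gives
$$\frac d{dt}\big(\Lambda_2(k_1^2)+\Lambda_3(e(k_1,k_2))\big)=\frac i4\Lambda_4(m_4).\tag{3.2}$$

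**Lemma 3.1.** *At the integer points of $\sum k_j=0$ in a dyadic box, we can write $m_4=q\,\Omega$ with $\|q\|_W\lesssim\mu_1^{2-2a}\log2\mu_1$.*

*Proof.* Write $m_4=m_{12}+m_{13}+m_{14}$, where $m_{12}=k_{12}(e(k_1,k_2)-e(k_3,k_4))$, and similarly for the other two. By Lemma A.1 and a dyadic decomposition of $k_{ij}$, each $e(k_i,k_j)$ has $W$ norm $O(\mu_1^{2-a}\log2\mu_1)$. There are three cases.

*Case 1: $\mu_1\gg\mu_3$, with $k_1,k_2$ the high frequencies.* Then
$$\Omega=k_{12}\big(\omega[k_1,-k_2]-\omega[k_3,-k_4]\big),$$
and the inverse of the bracket is a box symbol of size $\mu_1^{-a}$. This disposes of $m_{12}$. Next put
$$\tilde e(k,l)=(k+l)e(k,l)=\frac{k(k+l)^2}{\omega[k+l,k]-|l|^a}.$$
This function is odd, so
$$m_{13}+m_{14}=\sum_{j=3,4}\big(\tilde e(k_1,k_j)-\tilde e(k_1+k_{34},-k_j)\big).$$
The quantity $|k_j|^a$ is the same in both terms of each difference. By the mean value theorem, the sum is a box symbol in $(k_1,k_3,k_4)$ of size $\mu_1^{2-a}\mu_3$. It vanishes when $k_{34}=0$. Its quotient by $k_{34}=-k_{12}$ therefore has size $\mu_1^{2-a}$.

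*Case 2: $\mu_1\sim\mu_3\gg\mu_4$, or $\mu_1\sim\mu_4$ and three of the $k_j$ have the same sign.* Then $|\Omega|\sim\mu_1^{1+a}$, and we divide directly.

*Case 3: $\mu_1\sim\mu_4$ and $k_1,k_3>0>k_2,k_4$.* Then
$$\Omega=k_{12}k_{14}\int_0^1\!\!\int_0^1\omega''(k_1-\tau k_{12}-\tau'k_{14})\,d\tau\,d\tau',$$
and the integral is smooth and comparable to $\mu_1^{a-1}$. The term $m_{13}$ is smooth, homogeneous of degree $3-a$, and vanishes on $k_{12}=0$ and on $k_{14}=0$. So it is smoothly divisible by $k_{12}k_{14}$. Moreover
$$m_{12}=k_{12}k_{14}\int_0^1\big((\partial_k-\partial_l)e\big)(k_1-\tau k_{14},k_2+\tau k_{14})\,d\tau .$$
By Lemma A.1, the integral has $W$ norm $O(\mu_1^{1-a})$ on each dyadic range of $k_{12}$. The term $m_{14}$ is symmetric. ∎

### 3.3. Proof of Theorem 1.4

Patch the symbols $q$ with a dyadic partition of unity, and set
$$\mathcal E=\Lambda_2(k_1^2)+\Lambda_3(e)+\tfrac14\operatorname{Re}\Lambda_4(q).$$
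We apply Bernstein's inequality to all but the two highest frequencies. Since $\frac52-a<2$ and $3-2a<2$, the last two terms are at most $C(\|u\|_{L^2})\|u\|_{H^{1-\delta}}^2$. By interpolation, $\mathcal E+C_R\sim\|u\|_{H^1}^2+C_R$ for a suitable constant $C_R$.

By (3.2) and Lemma 3.1, $d\mathcal E/dt$ consists only of the terms of $\Lambda_4(q)$ in which one input is replaced by $\partial_x(u^2)$. We place the two highest inputs in $L^2$ and the others in $L^\infty$, and use $\|u^2\|_{H^1}\lesssim\|u\|_{L^\infty}\|u\|_{H^1}$. This gives
$$\Big|\frac{d\mathcal E}{dt}\Big|\lesssim\sum_{\mu_1}\mu_1^{1-2a}(\log2\mu_1)^3\,\|u\|_{L^\infty}^3\|u\|_{H^1}^2\lesssim\|u\|_{L^\infty}^3\|u\|_{H^1}^2.$$
By (3.1) and Gronwall's lemma,
$$\|u(t)\|_{H^1}\le e^{C(R)(1+|t|)}(1+\|u_0\|_{H^1}).$$

Since $s_\alpha<1$, Theorem 1.2 can be iterated in $H^1$ up to any time, and (2.8) propagates higher regularity. If $\alpha>\frac85$, then $\frac a2>s_\alpha$, and we can iterate in $H^{a/2}$ instead. A Galilean transformation restores the mean. ∎

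## 4. Gauge transform and normal forms: bilinear and multilinear estimates

### 4.1. Waves with a rough phase

Fix a small $\varepsilon_0>0$ depending only on $a$. A phase $\phi=x\xi-t\omega(\xi)+\theta(t,x,\xi)$, defined for $t$ in a subinterval of $[0,1]$, is *admissible at frequency $N$* if $\theta$ is real, smooth, periodic in $x$, and
$$|\partial_\xi^j\partial_x\theta|+N^{-a}|\partial_\xi^j\partial_t\theta|\le\varepsilon_0N^{1-j}\qquad(0\le j\le10,\ N/16\le\xi\le16N).\tag{4.1}$$
The associated waves are
$$Ec=\sum_{N/8\le k\le8N}c_ke^{i\phi(t,x,k)}.$$
We shall often remove a smooth amplitude from such a sum by expanding it in a Fourier series in $k$. Each term of the series only multiplies the $c_k$ by unimodular constants. We call this *separating variables*.

**Lemma 4.1.** *Let $E,E'$ be associated with admissible phases at frequencies $N,K$ on an interval $I$. Let $c,c'$ be unit vectors of $\ell^2$. Then:*

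- *(a) $\|Ec\|_{L^\infty L^2}\lesssim1$ and $\|Ec\|^4_{L^4(I;L^\infty)}\lesssim N^{1-a}(1+N^a|I|)$;*
- *(b) $\|Ec\,E'c'\|_{L^2(I\times\mathbb T)}^2\lesssim N^{-a}+|I|$ if $K\ll N$;*
- *(c) $\|Ec\|_{L^4(I\times\mathbb T)}^4\lesssim(N^{1-a}|I|)^{1/2}$.*

*Proof.* (a) We use a $TT^*$ argument with a smooth frequency cutoff $\chi$. By Poisson summation, the kernel is the periodization in $x$ of $\int\chi^2e^{i\Phi}d\xi$, where $\Phi=\phi(t,x,\cdot)-\phi(t',x',\cdot)$. Put $d=|x-x'|+N^a|t-t'|$. The contribution of $\theta$ to $\Phi^{(j)}$ is $O(\varepsilon_0dN^{1-j})$.

If $|x-x'|\not\sim N^a|t-t'|$, then $|\Phi'|\sim d$ and the integral is $O(N(1+Nd)^{-2})$. Schur's test at $t=t'$ now gives the first bound.

Otherwise $|\Phi''|\sim N^{a-1}|t-t'|$, and van der Corput's lemma applies. For $|t-t'|\le N^{-a}$ this concerns $O(1)$ terms of the periodization, so the whole kernel is $O((N^{a-1}|t-t'|)^{-1/2})$. The Hardy–Littlewood–Sobolev inequality gives the second bound on intervals of length $N^{-a}$, and we sum over these intervals.

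*A Jacobian estimate.* Let $c,c'$ be supported in intervals $J,J'$, and put
$$\mathcal D(\xi,\xi')=\phi_{x\xi}(\xi)\phi'_{t\xi}(\xi')-\phi_{t\xi}(\xi)\phi'_{x\xi}(\xi').$$
Suppose that there is a constant $V\neq0$ such that, uniformly in $(t,x)$:

- $\mathcal D/V-1$ is small in $C^5$ once $J\times J'$ is rescaled to the unit square;
- $|\phi_{t\xi}(\xi)-\phi'_{t\xi}(\xi')|\lesssim|V|$ on $J\times J'$.

We claim that
$$\|Ec\,E'c'\|_{L^2(I\times\mathbb T)}^2\lesssim|V|^{-1}+|I|.\tag{4.2}$$
Define
$$\Psi=\sum_{k\ne l}c_k\bar c_l\frac{e^{i(\phi(k)-\phi(l))}}{i(k-l)}+\sum_k|c_k|^2\phi_\xi(k),$$
and define $\Psi'$ in the same way from $c'$ and $\phi'$. For $\partial\in\{\partial_t,\partial_x\}$ we have
$$\partial\Psi=\sum_{k,l}c_k\bar c_l\,(\partial\phi)[k,l]\,e^{i(\phi(k)-\phi(l))}.\tag{4.3}$$
Separating variables and using (a), we get $\|\Psi'_x\|_{L^\infty L^1}\lesssim1$.

The function $G=\Psi-\Psi'$ is periodic in $x$, because $\|c\|=\|c'\|$. Its off-diagonal sums are $O(1)$ by Hilbert's inequality. Its diagonal part is $\sum|c_k|^2|c'_l|^2(\phi_\xi(k)-\phi'_\xi(l))$, whose derivative is $O(1)$ in $x$ and $O(|V|)$ in $t$. After subtracting a constant, we thus have $|G|\lesssim1+|V||I|$. Hence
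$$\Big|\iint(\Psi_x\Psi'_t-\Psi_t\Psi'_x)\Big|=\Big|\iint\partial_x(G\Psi'_t)-\partial_t(G\Psi'_x)\Big|\lesssim1+|V||I|.$$

By (4.3), the Jacobian on the left is the quadrilinear sum defining $|Ec|^2|E'c'|^2$, with an additional amplitude. This amplitude is the average of $\mathcal D$ over $[l,k]\times[l',k']$, so it equals $V$ times $1$ plus a term that is small in $C^5$. Let $C^*<\infty$ be the supremum of the left side of (4.2) over unit vectors supported in $J,J'$. Separating the four variables in the small term and using Cauchy–Schwarz, we obtain
$$|V|C^*\le C(1+|V||I|)+\tfrac12|V|C^*.$$
This proves (4.2).

(b) Cut both frequency ranges into $O(1)$ intervals of small relative length. By (4.1), the claim applies with $V=\omega'(\xi_0)-\omega'(\xi_0')\sim N^a$, where $\xi_0,\xi_0'$ are the centres of the intervals.

(c) Take $\phi'=\phi$. Then $\mathcal D$ vanishes on the diagonal, and
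$$\mathcal D=(\xi-\xi')\big(\omega'[\xi,\xi']+O(\varepsilon_0N^{a-1})\big),$$
with the corresponding bounds on derivatives at scale $N$. So (4.2) holds with $|V|\sim N^{a-1}W$ whenever $J,J'$ are at distance $\sim W$ and their lengths are a small multiple of $W$.

Make a Whitney decomposition of the set of pairs $(k,k')$, stopping at the scale $W_0=(N^{1-a}/|I|)^{1/2}\ge1$. At each scale, an interval occurs $O(1)$ times. On the diagonal squares use (a) and the trivial bound $O(W_0^{1/2})$ in $L^\infty$. This gives
$$\|(Ec)^2\|_{L^2}\lesssim(W_0|I|)^{1/2}+\sum_{W_0\le W\lesssim N}\big(N^{1-a}W^{-1}+|I|\big)^{1/2}\lesssim(N^{1-a}|I|)^{1/4}.\qquad∎$$

*Proof of Proposition 2.1.* An *$N$-atom* is a sum $\sum_{j\ge0}g^j$ with $g^j=2^{-j}Ec^j(t)$. Here $E$ has an admissible phase at frequency $N$. Each $c^j$ takes values in the unit ball of $\ell^2$, is constant on each of at most $4^jN^\nu$ disjoint intervals, and vanishes elsewhere.

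Atoms are bounded in $L^\infty L^2$. Summing Lemma 4.1 over the intervals gives
$$\|g^j\|_{L^4L^4}^4\lesssim8^{-j}N^{2\kappa},\qquad\|g^j\|_{L^4L^\infty}^4\lesssim4^{-j}N^{1-a}(N^\nu+N^a).\tag{4.4}$$
These bounds prove (2.5) for atoms when $K\sim N$, and for all $K,N$ when $\nu\ge a$. Suppose now that $\nu\le a$ and $K\ll N$. Let $\sum\tilde g^{j'}$ be a $K$-atom. We apply Lemma 4.1(b) on the common refinement of the intervals, and also the trivial bound $|E'c'|\lesssim K^{1/2}$. This gives
$$\|g^j\tilde g^{j'}\|_{L^2L^2}\lesssim\min(1,2^{-j-j'}K^{1/2}).$$
The sum over $j,j'$ is $O((\log2K)^2)$, hence $O(K^\kappa)$.

Let $\mathcal A_N$ consist of the functions $\min(1,N/K)g$ with $g$ a $K$-atom, for any $K$, and of the functions with $\|g\|_{L^\infty L^2}+\|g\|_{L^2L^\infty}\le1$. By the above, $\|fg\|_{L^2L^2}\lesssim\min(N,K)^\kappa$ for $f\in\mathcal A_N$ and $g\in\mathcal A_K$. Define
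$$\|f\|_{S_N}=\sup\Big\{\iint|fF|\ :\ \iint|gF|\le1\text{ for all }g\in\mathcal A_N\Big\}.$$
This norm satisfies Minkowski's integral inequality. By duality, any bound for a weighted mixed Lebesgue norm of $|g|$, or of an average of its translates, extends from $\mathcal A_N$ to the unit ball of $S_N$. This proves (2.4) and (2.5).

For $\nu=a$, apply the same remark to the $L^4L^\infty$ norm of the convolution of $|g|$ with $N(1+N|x|)^{-2}$. On $\mathcal A_N$ this norm is $O(N^{1/4})$, by (4.4) for atoms and by interpolation for the other elements. ∎

### 4.2. The gauge transform

Let $\omega_N$ be $\omega$ multiplied by a smooth even cutoff to $|\xi|\sim N$ that equals $1$ for $N/64\le|\xi|\le64N$. Let $\tilde{\mathcal L}_N$ be $\mathcal L_N$ with $\omega$ replaced by $\omega_N$.

**Lemma 4.2.** *For $N/16\le\xi\le16N$ there is a complex function $\Theta(t,x,\xi)$, periodic in $x$, such that for $j\le10$*
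$$|\partial_\xi^j\operatorname{Re}\Theta|+N^{-1}|\partial_\xi^j\partial_x\Theta|+N^{-1-a}|\partial_\xi^j\partial_t\Theta|\le C(X)N^{-j-\delta}.\tag{4.5}$$
*Moreover $\psi_\xi=e^{i(x\xi-t\omega(\xi))+\Theta}$ solves $\tilde{\mathcal L}_N\psi_\xi=r\psi_\xi$, where for $j\le2$*
$$\sup_\xi\iint N^j|\partial_\xi^jr|\,|gg'|\le C(X)N^{\nu-\delta}\|g\|_{S_N}\|g'\|_{S_N}.\tag{4.6}$$

*Proof.* Constants may depend on $X$. All the bounds below are stable under $N\partial_\xi$, so we only write them for $j=0$.

Let $\check\omega_N$ be the convolution kernel of $\omega_N(D)$ on $\mathbb R$, and let $\Delta_y\Theta=\Theta(x-y)-\Theta(x)$. Then
$$r=\partial_t\Theta+i\int\check\omega_N(y)e^{-iy\xi}\big(e^{\Delta_y\Theta}-1\big)\,dy+i\xi b+\tfrac12b_x+b\,\partial_x\Theta.\tag{4.7}$$
The part of the integral term that is linear in $\Theta$ equals $i(\omega_N(\xi+D)-\omega(\xi))\Theta$.

*Construction.* Put $\tilde\beta(k)=\beta(k/4)$ and define the real symbols
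$$n_1(k)=-\frac{(\xi+k/2)\beta(k)}{\omega[\xi+k,\xi]-|k|^a},$$
$$q_0(k,l)=\tfrac12\big(\beta(k)n_1(l)+\beta(l)n_1(k)\big)+\tfrac12n_1(k)n_1(l)\int_0^1\!\!\int_0^1\omega''(\xi+\tau k+\tau'l)\,d\tau\,d\tau',$$
$$n_2(k,l)=-\frac{\big(q_0(k,l)-\frac12n_1(k+l)\big)\tilde\beta(k)\tilde\beta(l)}{\omega[\xi+k+l,\xi]-\omega[k,-l]}.$$
For small $c_0$ both denominators are comparable to $N^a$. So $n_1$ is a box symbol of size $N^{1-a}$ on each dyadic range of $k$. Likewise $n_2$ is a box symbol of size $N^{1-2a}$ in the three variables $k$, $l$, $k+l$. We take $\Theta=\Theta_0+\Theta_1+\Theta_2$, with
$$\Theta_0=-i\int_0^t\sum_kq_0(k,-k)|\hat u(k)|^2\,dt',\qquad\Theta_1=\sum_{k\ne0}\frac{n_1(k)}k\hat u(k)e^{ikx},$$
$$\Theta_2=\sum_{k+l\ne0}\frac{n_2(k,l)}{k+l}\hat u(k)\hat u(l)e^{i(k+l)x}.$$

In (4.7), $\Theta_1$ cancels the terms linear in $u$. It creates a quadratic term with symbol $iq_0-\frac i2n_1(k+l)\mathbf 1_{k+l\ne0}$. Then $\Theta_0$ cancels the mean of this term, and $\Theta_2$ cancels the rest, up to the cutoffs. Thus $r=r_1+r_2+r_3$, where:

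- $r_1$ is quadratic in $u$, with symbol $-\frac i2n_1(k+l)(1-\tilde\beta(k)\tilde\beta(l))\mathbf 1_{k+l\neq0}$;
- $r_2$ is the contribution of the nonlinearity of (1.1) to $\partial_t\Theta_2$;
- $r_3=b\,\partial_x\Theta_2+i\int\check\omega_N(y)e^{-iy\xi}\big(e^{\Delta_y\Theta}-1-\Delta_y\Theta-\frac12(\Delta_y\Theta_1)^2\big)dy$.

*Proof of (4.5).* Write $\partial_tu=\partial_xv$ with $v=-|D|^au-\frac12u^2$. Choose $s'\le s$ with $(\frac12-a)^+<s'<\frac12$, and put $\delta'=s'+a-\frac12$. Since $u^2$ is bounded in $H^{2s'-1/2}$, the truncations to $|k|\le N$ satisfy
$$\|u_{\le N}\|_{H^{1/2}}\lesssim N^{a-\delta'},\qquad\|v_{\le N}\|_{H^{1/2}}\lesssim N^{2a-\delta'}.$$
For $f,g$ with spectrum in $|k|\le N$ we have $\sum|\hat f(k)|\lesssim(\log 2N)^{1/2}\|f\|_{H^{1/2}}$. The inequality $|k|+|l|\le|k+l|+2|kl|^{1/2}$ then gives
$$\sum_{k+l\ne0}\frac{|k|+|l|}{|k+l|}|\hat f(k)\hat g(l)|\lesssim\log 2N\,\|f\|_{H^{1/2}}\|g\|_{H^{1/2}}.$$
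These inequalities give the required bounds on $\partial_x\Theta$ and $\partial_t\Theta$.

Since $u$ is real, $\operatorname{Re}\Theta$ involves only the odd parts of $n_1$ and $n_2$. These symbols depend smoothly on $k/N$, $l/N$ and on the quantities $|k|^a$, $|l|^a$, $|k+l|^a$, $\omega[k,-l]$ divided by $N^a$. The last four quantities are even. Hence
$$|n_1(k)-n_1(-k)|\lesssim N^{-a}|k|,\qquad|n_2(k,l)-n_2(-k,-l)|\lesssim N^{-2a}(|k|+|l|).$$
The same inequalities now bound $\operatorname{Re}\Theta$.

*Proof of (4.6).* We omit translations of the factors and powers of $\log N$.

In $r_1$ both frequencies are comparable to some $K\gtrsim N$. By (2.5), its contribution is
$$\sum_{K\gtrsim N}N^{1-a+2\kappa}K^{-2s}\lesssim N^\gamma.$$

For $r_3$ we use Taylor's formula and $\int|y|^m|\check\omega_N|\lesssim N^{1+a-m}$. The exponential is bounded by (4.5), and any factor $N^{-a}u_K$ beyond the third is bounded in $L^\infty$. So $|r_3|$ is dominated by averages of $N^{1-2a}|u_{K_1}u_{K_2}u_{K_3}|$, with $K_1\ge K_2\ge K_3$ and $K_3\lesssim N$. By (2.5) and Bernstein's inequality, such a term contributes
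$$N^{1-2a}(K_1K_2)^{\kappa-s}K_3^{1/2-s}.\tag{4.8}$$

For $r_2$, localize the output to a frequency $K_0\lesssim N$ and apply Lemma A.2, leaving the output slot unsplit. The three resulting inputs have frequencies $K_1\ge K_2\ge K_3$, with $K_3\lesssim N$. Either the split slot has frequency $O(K_0)$, or the two copies of $u$ form the top pair. In both situations the resulting size is $N^{1-2a}\max(1,K_3/K_0)$. If $K_3\le K_0$, we get (4.8) again. Otherwise, Bernstein's inequality and (2.5) bound the $L^1L^\infty$ norm of the term by
$$N^{1-2a}K_3\|u_{K_1}u_{K_2}u_{K_3}\|_{L^1L^1}\lesssim N^{1-2a}(K_1K_2)^{-s}K_3^{1+\kappa-s}.\tag{4.9}$$

Since $\kappa<\min(s,\frac12)$, the sums of (4.8) and (4.9) are at most $N^{1-2a+(1+\kappa-3s)^+}$, up to logarithms. We conclude by (2.3). ∎

*Proof of Proposition 2.2.* For large $N$, the function $\theta=\operatorname{Im}\Theta$ defines an admissible phase. Let $\chi$ be a smooth cutoff supported in $[N/8,8N]$ and equal to $1$ on $[N/4,4N]$. Set $F=\mathcal L_Ng=\tilde{\mathcal L}_Ng$ and
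$$c_k(t)=\frac{\chi(k)}{2\pi}\int g\,\overline{\psi_k}\,dx,\qquad\text{so that}\qquad\dot c_k=\frac{\chi(k)}{2\pi}\int(F+\bar rg)\overline{\psi_k}\,dx.$$
Separating variables in $e^{\operatorname{Re}\Theta}$, we get $\|c(t)\|_{\ell^2}\lesssim\|g(t)\|_{L^2}$ from Lemma 4.1(a).

Test $\dot c$ against a step function $d(t)$ with values in the unit ball and at most $4^jN^\nu$ steps. By definition, $\|Ed\|_{S_N}\le2^j$. Separating variables and using (4.6), we obtain, for any family of at most $4^jN^\nu$ non-overlapping intervals $[t_i,t_i']$,
$$\sum_i\|c(t_i')-c(t_i)\|_{\ell^2}\le2^j\Gamma,\qquad\Gamma=C\|F\|_{S_N^*}+C(X)N^{\nu-\delta}\|g\|_{S_N}.$$
Start a new interval each time $c$ has moved by $2^{2-j}N^{-\nu}\Gamma$. This approximates $c$ uniformly, with that error, by a step function with at most $4^{j-1}N^\nu+1$ steps. Telescoping in $j$ writes $Ec$ as a multiple of an atom, and gives
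$$\|Ec\|_{S_N}\lesssim\|g\|_{L^\infty L^2}+N^{-\nu}\Gamma.$$

It remains to recover $g$. The operator $g\mapsto Ec-\chi(D)g$ has kernel
$$\frac1{2\pi}\sum_k\chi(k)e^{ik(x-y)}\int_0^1Ze^{\tau Z}d\tau,\qquad Z=i\theta(t,x,k)-i\theta(t,y,k)+\operatorname{Re}\Theta(t,y,k).$$
By (4.5), $|\partial_\xi^jZ|\le C(X)N^{-j-\delta}(1+N|x-y|)$. Poisson summation and three integrations by parts bound the kernel by the periodization of $C(X)N^{1-\delta}(1+N|x-y|)^{-2}$. Therefore
$$\|Ec-\chi(D)g\|_{S_N}\le C(X)N^{-\delta}\|g\|_{S_N}.$$
Since $g=2\operatorname{Re}\chi(D)g$, the terms $C(X)N^{-\delta}\|g\|_{S_N}$ are absorbed for $N\ge N_0(X)$. ∎

### 4.3. The normal form: proof of Proposition 2.3

We represent functions by pairing them with a test function $\varphi$. This produces monomials with inputs $(\varphi,f,u,\dots,u)$, in which $\varphi$ has frequency $N$. In particular $\mu_1\ge N$.

If $f=w$, let $M$ be the frequency of $w$. If $f=u$, let $M=\mu_1$, and regard a copy of $u$ of highest frequency as $f$. Put
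$$\bar x=\max(x,N),\qquad h(x)=x\bar x^{-a},\qquad\rho=h(\mu_1)/h(M).$$
The function $h$ is increasing. A regular monomial of order $n$ is called:

- a *remainder* if it has size $\rho\mu_3$ for $n=3$, or size $\rho\,h(\mu_3)\prod_{j\ge5}\bar\mu_j^{-a}$ for $n\ge4$;
- a *correction* if it has size $\rho\,\mu_1^{-a}\prod_{j\ge4}\bar\mu_j^{-a}$.

#### 4.3.1. The iteration

By skew-adjointness and the equations, applying $\mathcal L_N$ to a monomial with symbol $m$ produces the monomial with symbol $-i\Omega m$, minus the splitting described in Lemma A.2.

Applied to $\int\varphi P_Nf$, that lemma shows that $\mathcal L_Nf_N$ is a sum of remainders of order $3$. Indeed, the size is $\mu_3$ unless $w$ has the lowest frequency $M\ll N$, and then it is $N\sim\rho\mu_3$.

By Lemma A.1, a non-resonant remainder $m$ is cancelled by the correction $m/(i\Omega)$. We now check that splitting a correction of order $n$ gives remainders of order $n+1$. Primes refer to the new monomial. Put
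$$\Pi=\prod_{j\ge4}\bar\mu_j,\qquad\Pi'=\prod_{j\ge5}\bar\mu'_j,$$
and suppose that a slot of frequency $H$ splits into slots of frequencies $Y\ge Z$.

*First case: $Y\sim H$.* Then $\mu_1'\sim\mu_1$, $\Pi'\lesssim\Pi$ and $Z\lesssim\mu_3'$.

- If the factor at frequency $Z$ is $u$ or $b$, then $\rho'\sim\rho$ and the splitting costs $\mu_3'$. We conclude because $\mu_1^{-a}\mu_3'\lesssim h(\mu_3')$.
- If it is $w$, then $H=M$ and $M'=Z$. We conclude because $\rho\mu_1^{-a}M\lesssim h(\mu_1)\lesssim\rho'h(\mu_3')$.

*Second case: $Y\sim Z\gg H$.* Then $\mu_1'\sim\max(Y,\mu_1)$ and $\mu_3'\gtrsim\min(Y,\mu_1)\ge H$. To bound $\Pi'$ from above, we may discard any four of the new slots. Discard $Y$, $Z$ and two unsplit slots among the three highest old ones. This gives $\Pi'\lesssim\Pi\mu_1/\bar H$, so the new size is at most $\rho\,h(H)\,\Pi'^{-a}$.

- If the split input is $u$, then $\rho\lesssim\rho'$ and $h(H)\lesssim h(\mu_3')$.
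- If it is $w$, then $\rho h(H)=h(\mu_1)$ and $M'\sim Y$. We conclude because $h(\mu_1)h(Y)\lesssim h(\mu_1')h(\mu_3')$.

We cancel all non-resonant remainders of order less than a large integer $n_0$. Let $B_N$ be the sum of the corrections. Let $F_N$ be the sum of the resonant remainders and of the remainders of order $n_0$. Taking real parts, we may assume that both are real. Their spectra lie in $N/4\le|k|\le4N$ if $c_0n_0\le\frac18$.

Along the iteration $\mu_3$ does not decrease, up to constants. A frequency that disappears, namely $H$ in the second case, is $O(\mu_3')$. So there are $O((\log2\mu_3)^C)$ monomials with given $\mu_1$ and $\mu_3$.

#### 4.3.2. The estimates

Put
$$G=(N/\mu_1)^{\sigma+s},\qquad\ell(x)=(x/\bar x)^a,\qquad p(x)=\ell(x)x^{\frac12-s-a}.$$
Then $p(x)\le\ell(x)$, and $p(x)\le N^{-\delta_0}$ with $\delta_0=\min(a,s+a-\frac12)>0$.

Let $\|\varphi\|_{S_N}\le1$. For both choices of $(f,\sigma)$, the product of $N^\sigma\rho$ with the norms of all the inputs is at most
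$$C(X)\,M^\sigma\|f_{\sim M}\|_{S_M}\cdot G\,\ell(M)^{-1}\prod_{j\ge3}\mu_j^{-s}.$$
By the *cost* of a monomial we mean its contribution to $N^\sigma\|B_N\|_{S_N}$ or to $N^\sigma\|F_N\|_{S_N^*}$, divided by $C(X)M^\sigma\|f_{\sim M}\|_{S_M}$.

For remainders we apply (2.5) to the first and third inputs and to the second and fourth, ordered by frequency. The other inputs are handled by Bernstein's inequality. This introduces the factor $(\mu_3\mu_4)^\kappa\prod_{j\ge5}\mu_j^{1/2}$. There are four kinds of terms.

*Remainders of order $n_0$.* Since $\ell(M)^{-1}\le N^a$ and $s>\kappa$, the cost is at most
$$G\,N^a\,\mu_3^{1-a+\kappa-s}\,N^{-(n_0-4)\delta_0}.$$
By (2.2) and (2.3), $\sigma+s>(1-a+\kappa-s)^+$. So the cost is $O(\mu_1^{-2\delta})$ if $n_0$ is large.

*Corrections with $\mu_1\gg N$.* Here $\mu_3\ge N$, and we use the upper bound in (2.4). The product of the two highest inputs is estimated in $L^\infty L^1$ for the first norm, and in $L^2L^2$, by (2.5), for the second. We apply Bernstein's inequality to the output and to the other inputs. The cost is at most
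$$G\,\ell(M)^{-1}\mu_1^{\kappa-a}\mu_3^{\frac12-s}\prod_{j\ge4}p(\mu_j)\lesssim\Big(\frac{\mu_3}{\mu_1}\Big)^{\sigma+s+a-\kappa}\mu_3^{\frac12+\kappa-s-a}\lesssim\mu_1^{-2\delta},$$
by (2.3) and because $\sigma+s>\kappa$.

*Corrections with $\mu_1\sim N$.* Some input other than $\varphi$ has frequency $\sim N$. We place it in $S_N$ and the others in $L^\infty$. The cost is at most
$$G\,\ell(M)^{-1}\prod_{j\ge3}p(\mu_j).\tag{4.10}$$

*Resonant remainders.* Here $\mu_3\sim\mu_4$, so the cost is at most
$$G\,\ell(M)^{-1}\ell(\mu_3)\,\mu_3^\gamma\prod_{j\ge5}p(\mu_j).\tag{4.11}$$

Suppose that $M\sim\mu_1$. Then (4.10) is $O(\mu_1^{-2\delta})$ and (4.11) is $O(N^{\nu'}\mu_1^{-2\delta})$. For the latter we use $\gamma<0$ in case (I), and $\gamma<\min(\nu,2s)$ in case (II). All the terms bounded so far can be summed, and their total contribution to $\epsilon_N$ is at most $C(X)N^{-\delta/2}\|f\|_{S^{\sigma-\delta}}$. This finishes the proof for $f=u$.

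There remain (4.10) and (4.11) when $f=w$ and $M\ll\mu_1$, so that $M\le\mu_3$. The factor $\ell(M)^{-1}$ is cancelled by one of the other factors $\ell$, and both costs are $O(G\mu_3^{-2\delta})$. One of the two highest slots now contains $u$, and we keep its norm instead of bounding it by $X$. The total contribution to $\epsilon_N$ is at most
$$C(X)\|w\|_{S^{\sigma-\delta}}\sum_{K\gtrsim N}(N/K)^{\sigma+s}K^s\|u_K\|_{S_K}.$$
By Young's inequality, its $\ell^2$ norm in $N$ is at most $C(X)\|w\|_{S^{\sigma-\delta}}$. ∎

## Appendix A. Multilinear calculus

If $m$ is the Fourier transform of a finite measure on $\mathbb R^n$, let $\|m\|_W$ be the total mass of that measure. This is an algebra norm, and linear substitutions do not increase it.

A *box symbol of size $A$* is a function satisfying $|\partial^\beta m|\lesssim_\beta A\prod N_j^{-\beta_j}$ on a box $|k_j|\sim N_j$. Once smoothly cut off to the box, it has $\|m\|_W\lesssim A$. For example, $\omega[k,-l]$ is a box symbol of size $\max(|k|,|l|)^a$. To see this, use the integral formula when $k$ and $-l$ are comparable and of the same sign, and the quotient otherwise.

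A *monomial* of order $n$, frequencies $N_1,\dots,N_n$ and size $A$ is a form
$$\Lambda_n(m)=\sum_{k_1+\dots+k_n=0}m(k)\hat f_1(k_1)\cdots\hat f_n(k_n),\qquad\|m\|_W\lesssim A,$$
to which only frequencies $N_j/4\le|k_j|\le4N_j$ contribute. It is an average, of total mass $O(A)$, of integrals of products of translates of the localized inputs $(f_j)_{\sim N_j}$. We write $\mu_1\ge\dots\ge\mu_n$ for the $N_j$ in decreasing order, so that $\mu_1\sim\mu_2$. When $n=2$ we put $\mu_3=0$.

If $\mu_1\gg\mu_3$, the two highest slots, say $1$ and $2$, form the *top pair*. A monomial is *regular* if it has no top pair, or if
$$\|(\partial_1-\partial_2)^pm\|_W\lesssim_pA\mu_1^{-p}\quad\text{for all }p.$$
It is *non-resonant* if $n=3$ or $\mu_3\gg\mu_4$, and *resonant* otherwise. The constants implicit in $\gg$ are chosen successively and increase with $n$. Finally, $\Omega=\sum\omega(k_j)$.

**Lemma A.1.** *Dividing the symbol of a regular non-resonant monomial of size $A$ by $\Omega$ gives a regular monomial of size $A\mu_1^{-a}\mu_3^{-1}$.*

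*Proof.* Let $N_1\ge\dots\ge N_n$ and $k'=k_3+\dots+k_n$, so that $|k'|\sim\mu_3$. For $k\ge l>0$ we have $\omega(k+l)-\omega(k)-\omega(l)\sim k^al$. Hence $|\omega(k_1)+\omega(k_2)+\omega(k')|\sim\mu_1^a\mu_3$. This sum differs from $\Omega$ by $O(\mu_3^a\mu_4)$, so $|\Omega|\sim\mu_1^a\mu_3$.

Eliminating $k_1$, we have
$$\Omega=-k'\omega[k_2+k',k_2]+\sum_{j\ge3}\omega(k_j).$$
Where $|k_2+k'|\sim\mu_1$, this satisfies the bounds of a box symbol of size $\mu_1^a\mu_3$ in $(k_2,\dots,k_n)$. After a cutoff, $1/\Omega$ is therefore a box symbol of size $\mu_1^{-a}\mu_3^{-1}$ in these variables. ∎

To *split* a slot is to perform the relevant substitution among
$$u\to\tfrac12\partial_x(u^2),\qquad w\to\partial_x(uw),\qquad\varphi\to b\varphi_x+\tfrac12b_x\varphi,$$
and to decompose the new factors $u,w,b$ dyadically. The slot of $\varphi$ keeps the frequency $N$, and its support widens by at most $2c_0N$. Thus a slot of frequency $H$ is replaced by two slots of frequencies $Y\ge Z$. Either $Y\sim H$, or $Y\sim Z\gg H$.

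**Lemma A.2.** *The sum of the splittings of all the slots of a regular monomial of size $A$ is a sum of regular monomials of size $AH$. When $Y\sim H$ and the factor at frequency $Z$ is $u$ or $b$, the size improves to $A\mu_3'$, where $\mu_3'$ is the third highest new frequency. If some slots are left unsplit, the bound $AH$ remains valid, and so does the improvement provided both slots of the top pair are split.*

*Proof.* The size $AH$ follows from the algebra property.

For regularity, suppose that the new monomial has a top pair. If this pair consists of the two new slots, then $m$ depends only on the sum of their frequencies, which is annihilated by $\partial_1-\partial_2$. Otherwise $\mu_1'\sim\mu_1$ and $\mu_3'\gtrsim\mu_3$. The top pair then descends from an old top pair, and regularity is inherited.

For the improvement, note that $H\lesssim\mu_3'$ unless the split slot belongs to a top pair and $Z\ll c_0\mu_1$. In that situation we add the contributions of the two slots of the pair. If one of them contains $\varphi$, then $\mu_1\sim N$ and $b_Z=u_Z$. Let $l$ be the frequency of $u_Z$, and omit the other variables. Up to a factor $i$ and the cutoff in $l$, the combined symbol is
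$$(k_1+\lambda_1l)\,m(k_1+l,k_2)+(k_2+\lambda_2l)\,m(k_1,k_2+l),\qquad\lambda_i\in\{\tfrac12,1\}.$$
It equals
$$\big(k_1+k_2+(\lambda_1+\lambda_2)l\big)m(k_1,k_2+l)+(k_1+\lambda_1l)\,l\int_0^1(\partial_1-\partial_2)m\big(k_1+\tau l,k_2+(1-\tau)l\big)\,d\tau.$$
In the first term, substitute $k_1+k_2=-l-\sum_{j\ge3}k_j$. In the second, use the regularity of $m$. Both terms are then regular of size $A\max(Z,\mu_3)\sim A\mu_3'$. ∎

## References

1. A. Ai, G. Liu, *The dispersion generalized Benjamin–Ono equation*, arXiv:2407.01472.
2. A. Babin, A. Ilyin, E. Titi, *On the regularization mechanism for the periodic Korteweg–de Vries equation*, Comm. Pure Appl. Math. 64 (2011).
3. N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).
4. M. Christ, J. Colliander, T. Tao, *Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations*, Amer. J. Math. 125 (2003).
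5. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Sharp global well-posedness for KdV and modified KdV on $\mathbb R$ and $\mathbb T$*, J. Amer. Math. Soc. 16 (2003).
6. M. Hadac, S. Herr, H. Koch, *Well-posedness and scattering for the KP-II equation in a critical space*, Ann. Inst. H. Poincaré C 26 (2009).
7. S. Herr, *Well-posedness for equations of Benjamin–Ono type*, Illinois J. Math. 51 (2007).
8. M. Ifrim, D. Tataru, *Well-posedness and dispersive decay of small data solutions for the Benjamin–Ono equation*, Ann. Sci. Éc. Norm. Supér. 52 (2019).
9. N. Jöckel, *Well-posedness of the periodic dispersion-generalized Benjamin–Ono equation in the weakly dispersive regime*, arXiv:2305.05638.
10. C. Klein, J.-C. Saut, *A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation*, Phys. D 295/296 (2015).
11. H. Koch, N. Tzvetkov, *On the local well-posedness of the Benjamin–Ono equation in $H^s(\mathbb R)$*, Int. Math. Res. Not. (2003).
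12. F. Linares, D. Pilod, J.-C. Saut, *Dispersive perturbations of Burgers and hyperbolic equations I: local theory*, SIAM J. Math. Anal. 46 (2014).
13. L. Molinet, *Global well-posedness in $L^2$ for the periodic Benjamin–Ono equation*, Amer. J. Math. 130 (2008).
14. L. Molinet, D. Pilod, S. Vento, *On well-posedness for some dispersive perturbations of Burgers' equation*, Ann. Inst. H. Poincaré C 35 (2018).
15. L. Molinet, D. Pilod, S. Vento, *Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation*, arXiv:2506.17801.
16. F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
17. A. R. Said, *A geometric proof of the quasi-linearity of the water-waves system*, arXiv:2002.02940.
18. A. R. Said, *Regularity results on the flow maps of periodic dispersive Burgers type equations and the Gravity-Capillary equations*, arXiv:2103.03576.
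19. A. R. Said, *On the Cauchy problem of dispersive Burgers type equations*, arXiv:2103.03588.
20. T. Tao, *Global well-posedness of the Benjamin–Ono equation in $H^1(\mathbb R)$*, J. Hyperbolic Differ. Equ. 1 (2004).
21. L. Tu, Y. Zhou, *Physical space proof of bilinear estimates and applications to nonlinear dispersive equations*, arXiv:2410.13656.
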